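\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\ve}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\lessapprox}
\newcommand{\sech}{\operatorname{sech}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}

\begin{document}
\title{Almost global existence of small-energy solutions of the Serre equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Cauchy problem on the line for the Serre (Green--Naghdi) system of water-wave theory. We prove that, for every $M$, sufficiently smooth data of energy $O(\ve^2)$ generate a solution that remains smooth, small and of positive depth for $|t|\le\ve^{-M}$. No decay at infinity is required beyond square integrability, and the data may contain any number of solitary waves. In the Boussinesq and Camassa--Holm regimes this replaces the existence time $O(1/\ve)$ by an arbitrary power of $1/\ve$. The proof uses interaction Morawetz estimates on a finite ladder of high frequencies, where the system is defocusing. At low frequencies it uses only exact conservation laws.
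\end{abstract}
\maketitle

\section{Introduction}
The Serre, or Green--Naghdi, equations \cite{S,SG,GN} describe long surface waves that travel in both directions over a flat bottom. In nondimensional variables the depth $\eta>0$ and the mean horizontal velocity $u$ satisfy
\begin{equation}\label{serre}
\eta_t+(\eta u)_x=0,\qquad
u_t+\eta_x+uu_x-\frac1{3\eta}\bigl[\eta^3(u_{xt}+uu_{xx}-u_x^2)\bigr]_x=0 .
\end{equation}
We take $x\in\R$ and prescribe $(\eta,u)=(\eta_0,u_0)$ at $t=0$. Smooth solutions conserve the energy
\begin{equation}\label{energy}
\tfrac12\int\bigl[\eta u^2+\tfrac13\eta^3u_x^2+(\eta-1)^2\bigr]dx .
\end{equation}
For every $A>0$ there is a solitary wave of speed $\sqrt{1+A}$ with profile $\eta=1+A\sech^2\bigl(x\sqrt{3A/(4+4A)}\bigr)$. Thus even small solutions need not disperse.

Li \cite{Li} proved local well-posedness for $(\eta-1,u)\in H^s\times H^{s+1}$, $s>3/2$, when the depth is bounded below. For data of size $\ve$ the known existence time is $O(1/\ve)$, cf. \cite{AL,I}. Whether dispersion keeps solutions smooth for longer is a basic question about the model. It is raised in Lannes's survey \cite{L} and examined numerically in \cite{DK}; see \cite{BG,G} for conditional blow-up results and for modified systems. The question also underlies the numerical analysis of \eqref{serre}. Antonopoulos, Dougalis and Mitsotakis \cite{ADM} proved optimal-order error estimates for Galerkin approximations of the periodic problem, assuming that a smooth solution of positive depth exists on the time interval considered. They then computed the resolution of initial profiles into solitary waves, and overtaking collisions, over long times.

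For related models the time $1/\ve$ has been improved by fixed powers. Normal forms give $\ve^{-2}$ for gravity waves in finite depth \cite{HIT}. Strichartz estimates give improvements for scalar long-wave models and for two-dimensional Boussinesq systems \cite{MT,ST}. Existence for times $\ve^{-M}$, with the required regularity growing with $M$, is known for periodic capillary-gravity waves and almost all values of a parameter \cite{BD}. That argument excludes resonances, which cannot be done on the line. The work closest to ours in method is that of Ifrim and Tataru \cite{IT1,IT4}. They obtain global dispersive solutions from small non-localized data for cubic defocusing equations with phase-rotation symmetry. The system \eqref{serre} is outside that class, since it is quadratic, its long waves are resonant, and it has arbitrarily small solitary waves.

Here we consider data with
\begin{equation}\label{data}
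\|\eta_0-1\|_s+\|u_0\|_{s+1}\le R,\qquad \|\eta_0-1\|+\|u_0\|_1\le\ve ,
\end{equation}
where $R$ is arbitrary. We prove (Theorem \ref{main}) that for every $M$, if $s$ is large enough and $\ve$ is small enough, the solution exists for $|t|\le\ve^{-M}$ and remains small in any prescribed Sobolev norm. To our knowledge no existence time beyond $O(1/\ve)$ was previously available for such data. We do not prove global existence.

In section 2 we write \eqref{serre} in mass coordinates as a semilinear system. We remove part of its quadratic terms by a normal form in the manner of Shatah \cite{Sh}, and show that short waves are defocusing. The sign agrees with the modulational stability found in \cite{TGS}. In section 3 we estimate bilinear $L^2$ norms and $L^6$ norms in space-time. The tools are frequency-localized densities and fluxes, their quartic corrections, and the positive sextic term in an interaction Morawetz identity. We take these from \cite{IT1,IT4}, which build on \cite{CKSTT,PV}.

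The new point is that the low frequencies need not disperse. We treat them as a single block by means of an exact conservation law, and let their space-time norms grow with time. We then show that all the norms gain a fixed power of $\ve$ each time the frequency threshold is raised by a fixed number of steps. In section 4 finitely many such gains are used to offset the growth over a time $\ve^{-M}$. We also deduce the corresponding result for the scaled equations.

We write $\|\cdot\|$, $\|\cdot\|_\infty$ and $\|\cdot\|_s$ for the norms of $L^2(\R)$, $L^\infty(\R)$ and $H^s(\R)$. Norms with subscript $L^p$ are taken over $[0,T]\times\R$, and $L^\infty L^p$ means $L^\infty(0,T;L^p(\R))$. We put $D=-i\partial_y$, $\langle k\rangle=(1+k^2)^{1/2}$, $\tau_zf=f(\cdot-z)$, and normalize the Fourier transform by $f=\int\hat f(k)e^{iky}dk$. The function $\varphi$ is smooth and even, with $0\le\varphi\le1$, $\varphi=1$ on $[-\frac12,\frac12]$, and support in $[-1,1]$. Integers $m\ge1$, $M\ge2$ and a number $\theta\in(0,\frac12)$ are fixed throughout.

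\section{Reduction to a semilinear system}
\subsection{Mass coordinates and multilinear forms}
Define the mass coordinate $y$ by $dy=\eta\,dx-\eta u\,dt$. Regard $u$ and $h=\eta$ as functions of $(y,t)$, and put $v=1/h$, $r=1-v$. Then $\partial_x$ becomes $h\partial_y$, the material derivative becomes $\partial_t$, and \eqref{serre} takes the well-known form
\begin{equation}\label{lag}
r_t+u_y=0,\qquad u_t+p_y=0,\qquad p=\tfrac12(h^2-1)+\tfrac13h^2h_{tt}.
\end{equation}
Since $v_{tt}=-p_{yy}$ and $h_t=-h^2u_y$, the last relation is equivalent to $(1-\frac13\partial_y^2)p=r+F$, where
\begin{equation}\label{F}
\begin{aligned}
F&=(1-v^4)p+\tfrac12(v^2-v^4)-r+\frac{2u_y^2}{3v}\\
&=4rp-\tfrac52r^2+\tfrac23u_y^2-6r^2p+2r^3+\tfrac23ru_y^2+\text{terms of degree}\ge4 .
\end{aligned}
\end{equation}
One returns to $x$ by $dx=v\,dy+u\,dt$. For integer $s\ge1$ and $\frac12\le h\le2$ the change of variables preserves $C_t(H^s\times H^{s+1})$. The norms in the two coordinates are comparable, with constants depending on a bound for either of them.

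Let $c(k)=(1+k^2/3)^{-1/2}$ and $\omega(k)=kc(k)$. Then
\begin{equation}\label{omega}
\omega'=c^3,\qquad\omega''=-kc^5,\qquad\omega(k)=\sqrt3+O(k^{-2})\quad\text{as }k\to+\infty .
\end{equation}
For $\sigma=\pm$ define the real functions $a_\sigma=\frac12(r+\sigma c(D)^{-1}u)$. Thus $r=a_++a_-$, $u_y=i\omega(D)(a_+-a_-)$ and $p=c(D)^2(r+F)$, and \eqref{lag} becomes
\begin{equation}\label{aeq}
\partial_ta_\sigma=-i\sigma\omega(D)\bigl(a_\sigma+\tfrac12F\bigr).
\end{equation}
When $\|r\|_\infty\le\frac12$, the energy \eqref{energy} is comparable to $\|a\|^2$.

A \emph{frequency} is a pair $\xi=(\sigma,k)$, and its \emph{modulus} is $|k|$. We put $-\xi=(\sigma,-k)$ and $\Omega(\xi)=\sigma\omega(k)$. Given $\xi_1,\dots,\xi_n$, we write
\[
\Sigma=k_1+\dots+k_n,\qquad\Phi=\Omega(\xi_1)+\dots+\Omega(\xi_n).
\]
A symmetric symbol $d(\xi_1,\dots,\xi_n)$ defines the form of degree $n$
\[
d[a](y)=\sum_{\sigma_1,\dots,\sigma_n}\int d(\xi_1,\dots,\xi_n)\,e^{i\Sigma y}\prod_i\hat a_{\sigma_i}(k_i)\,dk_1\cdots dk_n ,
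\]
and likewise a form with distinct arguments. The symbol of a form with two components is written $d(\sigma;\xi_1,\dots,\xi_n)$. We call a symbol \emph{even} or \emph{odd} if it is real, and even or odd under the simultaneous change $\xi_i\mapsto-\xi_i$. Let $\mathcal S$ be the class of smooth symbols that are bounded together with all their derivatives.

We shall use the norm
\[
\|f\|_*=\sup_{n\in\mathbb Z}\,\langle n\rangle^{m+1}\|\hat f\|_{L^2(n,n+1)} .
\]
It is dominated by $\|f\|_{m+1}$, and it dominates $\|f\|_m$ and $\int|\hat f|$. The sequences that are $O(\langle n\rangle^{-m-1})$ form a convolution algebra, so forms with bounded symbols are bounded for $\|\cdot\|_*$.

If $\|a\|_*$ is small, we may solve \eqref{F} by a Neumann series. This gives $F=\sum_{n\ge2}F_n[a]$, with even symbols $F_n\in\mathcal S$ whose suprema grow at most geometrically. Hence
\[
\partial_ta=-i\Omega(D)a-i\sum_{n\ge2}N_n[a],\qquad N_n=\tfrac12\sigma\omega(\Sigma)F_n ,
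\]
and $N_n\in\mathcal S$ is odd. For $s\ge m+1$ this is an ordinary differential equation in $H^s$. The usual product estimate bounds its right-hand side by a constant times $\|a\|_s$. Therefore an $H^s$ solution can be continued as long as $\|a\|_*$ stays small.

\subsection{A partial normal form}
\begin{lemma}\label{nf}
There are a constant $K>3$ and an even symbol $Q\in\mathcal S$ of degree two such that $b=a+Q[a]$ is an analytic change of variables near $0$ for $\|\cdot\|_*$, and
\begin{equation}\label{beq}
\partial_tb=-i\Omega(D)b-i\sum_{n\ge2}G_n[b],\qquad G_n\in\mathcal S\text{ odd}.
\end{equation}
On the support of $G_2$, if one of $|k_1|,|k_2|$ exceeds $K$, then the other is at most $1$.
\end{lemma}
\begin{proof}
Put
\[
\psi=\bigl(1-\varphi(k_1/K)\varphi(k_2/K)\bigr)\bigl(1-\varphi(k_1)\bigr)\bigl(1-\varphi(k_2)\bigr),\qquad
Q=\frac{\psi N_2}{\sigma\omega(\Sigma)-\Phi}.
\]
On the support of $\psi$ the two largest of $|k_1|,|k_2|,|\Sigma|$ are at least $K/4$. By \eqref{omega} they contribute $0$ or $\pm2\sqrt3$ to the denominator, up to $O(K^{-2})$. For large $K$ the denominator therefore has modulus at least $\frac14$, unless $|\Sigma|<\frac12$ and $\sigma_1=\sigma_2$. In that case it equals $\Sigma\,(\sigma c(\Sigma)+O(K^{-3}))$, where the second factor has bounded derivatives, while $N_2$ contains the factor $\omega(\Sigma)=\Sigma c(\Sigma)$. Thus $Q\in\mathcal S$, and $Q$ is even.

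The map $a\mapsto b$ is inverted by a convergent power series with even symbols in $\mathcal S$. Differentiating $b$ in time gives \eqref{beq} with $G_2=(1-\psi)N_2$.
\end{proof}

For $\xi=(\sigma,k)$ let $g(\xi)=3G_3(\sigma;\xi,\xi,-\xi)$. The next lemma says that short waves are defocusing.

\begin{lemma}\label{defoc}
We have $\sigma g(\xi)\to-3\sqrt3/4$ as $k\to+\infty$. In particular, for large $k$ we have $|g|\ge1$, and both $g$ and $\Omega''$ have the sign $-\sigma$.
\end{lemma}
\begin{proof}
By the symmetry $(y,u)\mapsto(-y,-u)$ we may take $\sigma=+$. Insert $a=b-Q[b]+\cdots$ in \eqref{aeq} and compare the cubic symbols at $(\xi,\xi,-\xi)$. The cubic part of the change of variables drops out, because there $\Phi=\Omega(\xi)$. Also, $G_2$ vanishes and $\psi=1$ at $(\xi,\pm\xi)$. It follows that $g$ is $\omega(k)/4$ times the coefficient of $\cos ky$ in the cubic part of $F$, evaluated at $a=b-Q[b]$ with $b_+=2\cos ky$, $b_-=0$.

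We compute the limits of the Fourier coefficients as $k\to\infty$. At first order
\[
r^{(1)}=2\cos ky,\qquad u_y^{(1)}=-2\sqrt3\sin ky,\qquad p^{(1)}=0 ,
\]
so that $F^{(2)}=-1-9\cos2ky$. The ratio $-Q/F_2$ tends to $-\frac12$ in both components on the mean. On the second harmonic it tends to $\frac12$ in the component $+$ and to $-\frac16$ in the component $-$. Hence $a_+^{(2)}=\frac12-\frac92\cos2ky$ and $a_-^{(2)}=\frac12+\frac32\cos2ky$, which gives
\[
r^{(2)}=1-3\cos2ky,\qquad u_y^{(2)}=6\sqrt3\sin2ky,\qquad p^{(2)}=c(D)^2(r^{(2)}+F^{(2)})=0 .
\]
By \eqref{F} the cubic part of $F$ is
\[
-5r^{(1)}r^{(2)}+\tfrac43u_y^{(1)}u_y^{(2)}+2(r^{(1)})^3+\tfrac23r^{(1)}(u_y^{(1)})^2 .
\]
Its coefficient of $\cos ky$ is $5-24+12+4=-3$.
\end{proof}

\section{Space-time estimates at high frequencies}
\subsection{Frequency boxes and products}
In this section $C$ denotes exponents that depend only on $m$ and $M$. Let $\ell$ be a large integer and put
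\[
\delta=\ve^{1/\ell},\qquad\Lambda=\delta^{-1/\ell},\qquad J=16M(\ell+3),\qquad
\lambda_J=\Lambda,\qquad\lambda_{j-1}=\lambda_j^{1/\ell}\ \ (1\le j\le J),\qquad\nu=\ve^{3M}.
\]
The constants implied by $\lesssim$ may depend on $m,M,\theta,\ell,R$, but not on $\ve$, on $T$ or on the frequencies. We write $A\la B$ for $A\lesssim\delta^{-C}B$. We fix $\ell$ so large that, for each of the finitely many exponents that occur,
\begin{equation}\label{ell}
C<\ell,\qquad\delta^{-C}\le\ve^{-1/20},\qquad\Lambda^C\le\min(\delta^{-1/2},\ve^{-\theta/2}).
\end{equation}
We then take $s=m+1+2M\ell^{J+2}$, so that $\lambda_0^{m+1-s}=\ve^{2M}$. Finally $\ve$ is taken sufficiently small. Note that $\lambda_0$ and all the ratios $\lambda_j/\lambda_{j-1}$ tend to infinity as $\ve\to0$.

Choose an even $\chi\in C_c^\infty(-1,1)$ with $\sum_n\chi(\cdot-n)=1$. A \emph{box} $I$ consists of a sign $\sigma_I$ and a centre $k_I\in\delta\mathbb Z$. We put
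\[
\chi_I(k)=\chi\bigl((k-k_I)/\delta\bigr),\qquad b_I=\chi_I(D)b_{\sigma_I},\qquad w_I=\langle k_I\rangle^{m+1}.
\]
Changing the sign of $k_I$ replaces $b_I$ by its conjugate. Two boxes are \emph{$j$-transversal} if
\[
\sigma_I\ne\sigma_{I'}\qquad\text{or}\qquad\bigl||k_I|-|k_{I'}|\bigr|\ge(j+1)\Lambda^5\delta .
\]
For $0\le j\le J$ define
\begin{align*}
E_j&=\sup\bigl\{w_I\|b_I\|_{L^\infty L^2}:\ |k_I|\ge\lambda_j\bigr\},\\
B_j&=\sup\bigl\{w_Iw_{I'}\|b_I\,\tau_zb_{I'}\|_{L^2}:\ |k_I|\ge\lambda_j,\ I\text{ and }I'\text{ are $j$-transversal},\ z\in\R\bigr\},\\
S_j^6&=\sup_{\sigma,\ k_0\ge\lambda_j}\langle k_0\rangle^{6(m+1)}\sum_{\sigma_I=\sigma,\ |k_I-k_0|\le1}\|b_I\|_{L^6}^6,
\end{align*}
and let $X_j=E_j^2+B_j^2+S_j^6$. These quantities are nonincreasing in $j$.

Throughout this section we assume that the data satisfy \eqref{data}, that the solution exists in $H^s$ on $[0,T]$, and that
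\begin{equation}\tag{H}\label{H}
T\le\ve^{-M},\qquad\sup_{0\le t\le T}\|a(t)\|_*\le\ve^{1/2},\qquad E_J\le\ve^M .
\end{equation}
Conservation of energy gives $\|b(t)\|\lesssim\ve$. Using this for moduli up to $\Lambda+1$, and the bound on $E_J$ for the others, we obtain
\begin{equation}\label{basic}
\|b(t)\|_*\lesssim\Lambda^{m+1}\ve,\qquad w_I\bigl(\|b_I(t)\|+\|b_I(t)\|_\infty\bigr)\la\ve .
\end{equation}
The second bound uses Bernstein's inequality. Consequently
\begin{equation}\label{start}
X_0\le\ve^{-M},\qquad\|\mathcal R(t)\|_*\la\ve^{4M+1},\quad\text{where }\mathcal R=\sum_{n>4M}G_n[b].
\end{equation}

We estimate forms by splitting each argument into boxes, and use two elementary facts. First,
\begin{equation}\label{kernel}
d[b_{I_1},\dots,b_{I_n}]=\int\mathcal K(z)\prod_i\tau_{z_i}b_{I_i}\,dz,\qquad
\int|\mathcal K|\lesssim\max_{|\alpha|\le n+1}\delta^{|\alpha|}\sup|\partial^\alpha d| ,
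\end{equation}
where the supremum is over $|k_i-k_{I_i}|\le2\delta$. Second, $\sum_Iw_I^{-1}\la1$. Suppose moreover that, on the support of $d$, the frequencies can be divided into two groups whose sums are $k_0+O(1)$ and $-k_0+O(1)$. The convolution property of the weights then gives
\begin{equation}\label{sum}
\sum\prod_iw_{I_i}^{-1}\la\langle k_0\rangle^{-2(m+1)},
\end{equation}
where the sum is over the tuples of boxes that meet the support. It thus suffices to estimate weighted products.

\begin{lemma}\label{prod}
Let $1\le j\le J$ and $4\le n\lesssim1$. Suppose that $|\sum_ik_{I_i}|\lesssim1$ and $\max_i|k_{I_i}|\gtrsim\lambda_j$, and let $P=\|\prod_{i=1}^nw_{I_i}\tau_{z_i}b_{I_i}\|_{L^1}$.

\emph{(i)} If $n=4$, then $P\le B_{j-1}^2$, unless three of the boxes have the same sign $\sigma$ and moduli within $\frac12$ of one another.

\emph{(ii)} If $n\ge5$, then $P\la B_{j-1}(B_{j-1}+S_{j-1}^3)+\ve S_{j-1}^6$, unless $n=6$ and no two of the boxes are $(j-1)$-transversal. In that case $P\lesssim S_{j-1}^6$.
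\end{lemma}
\begin{proof}
Order the boxes by decreasing modulus. The first two have modulus $\gtrsim\lambda_j$. In this proof transversal means $(j-1)$-transversal.

(i) If either of the pairings $\{13,24\}$, $\{14,23\}$ consists of transversal pairs, we apply the Cauchy--Schwarz inequality. Otherwise there are two non-transversal pairs with a common box, which is the exceptional case.

(ii) Call a box low if its modulus is less than $\lambda_{j-1}$. A low box is transversal to each of the first two. If there are two low boxes, we pair them with the first two and obtain $B_{j-1}^2$. If there is exactly one, we pair it with the first and place three other factors in $L^6$, obtaining $B_{j-1}S_{j-1}^3$. The same bound holds if there is no low box and some pair is transversal. In the remaining case all the moduli are large and nearly equal. Since $|\sum k_{I_i}|\lesssim1$, $n$ is even, and we place six factors in $L^6$. In every case each unused factor contributes $\delta^{-C}\ve$ by \eqref{basic}.
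\end{proof}

\subsection{Densities and fluxes}
Let $\rho$ and $\gamma$ be finite sums of forms in $b$ with even symbols. By \eqref{beq},
\begin{equation}\label{df}
\partial_t\rho+\partial_y\gamma=f,\qquad f=-i\sum_nf_n[b]+\text{terms containing }\mathcal R ,
\end{equation}
where the sum is finite and the symbols $f_n$ are odd. We call $\rho$ the density, $\gamma$ the flux and $f$ the source. Subtracting a form $\alpha[b]$ of degree $n$ from $\rho$, and adding a form $\beta[b]$ of degree $n$ to $\gamma$, replaces $f_n$ by $f_n-\Phi\alpha-\Sigma\beta$. The other changes in $f$ are of higher degree.

Let $\Theta\in\mathcal S$ be an even cutoff in four frequencies, with bounds independent of $\ve$, with the following properties. It equals $1$ if all moduli are at most $4\Lambda$ and three of the frequencies have the same $\sigma$ and moduli within $1$ of one another. It vanishes unless the same holds with $5\Lambda$ and $2$ in place of $4\Lambda$ and $1$.

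Below, $\tau$ is $\delta$ or $1$, and a symbol is \emph{$\tau$-regular} if its derivatives of any order $\alpha$ are $\lesssim(\Lambda/\tau)^{C(1+|\alpha|)}$.

\begin{lemma}\label{corr}
Let $1\le j\le J$. Suppose that the symbols of $\rho$ and $\gamma$ are $\tau$-regular and supported in $|\Sigma|\lesssim1$, and that
\begin{itemize}
\item $f_2=0$;
\item on the support of $f_3$, two moduli are $\gtrsim\lambda_j$ and the third is at most $1$;
\item on the support of $f_n$, $4\le n\le4M$, some modulus is $\gtrsim\lambda_j$.
\end{itemize}
Then one can add to $\rho$ and $\gamma$ cubic and quartic forms with even $\tau$-regular symbols, supported within $O(\tau)$ of the supports of $f_3$ and $\Theta f_4$ respectively, so that the new source has no cubic part and its quartic part vanishes where $\Theta=1$. The corrections satisfy $f_3=-\Phi\rho_3+\Sigma\gamma_3$ and $\Theta f_4=-\Phi\rho_4+\Sigma\gamma_4$.
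\end{lemma}
\begin{proof}
Let $q$ be $f_3$ or $\Theta f_4$. We first show that $\alpha_0=q/\Phi$ is $\tau$-regular on the hyperplane $\Sigma=0$.

In the cubic case let $|k_3|\le1$. If $\sigma_1\ne\sigma_2$, then $|\Phi|\ge1$ by \eqref{omega}. If $\sigma_1=\sigma_2$, then $\Phi=k_3\bigl(\sigma_3c(k_3)+O(\lambda_j^{-3})\bigr)$. At $k_3=0$ we have $\xi_2=-\xi_1$ and $\xi_3=-\xi_3$, so the odd symmetric symbol $q$ vanishes. Hence the quotient is regular, uniformly in $k_1$.

In the quartic case all four moduli are large. If the three $k_i$ of nearly equal modulus have the same sign, the fourth modulus is about three times theirs, and $|\Phi|\ge1$. Otherwise the four moduli differ by $O(1)$, and two of the $k_i$ are positive and two negative. Then $|\Phi|\ge1$ unless all the $\sigma_i$ agree. If they agree, write the $k_i$ as $\kappa_1,\kappa_2,-\kappa_3,-\kappa_4$ with $\kappa_i>0$. On $\Sigma=0$ we have
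\begin{equation}\label{phase}
\Phi=(\kappa_1-\kappa_3)(\kappa_1-\kappa_4)\,e,\qquad
e=\int_0^1\!\!\int_0^1\Omega''\bigl(\kappa_3+t(\kappa_1-\kappa_3)+t'(\kappa_4-\kappa_1)\bigr)dt\,dt',
\end{equation}
and $|e|\gtrsim\Lambda^{-4}$. Being odd and symmetric, $q$ vanishes on each of the planes $\kappa_1=\kappa_3$ and $\kappa_1=\kappa_4$. So the quotient is again regular.

Now put, with $n=3$ or $4$,
\[
\alpha=\varphi(\Sigma/\tau)\,\alpha_0(k_1-\Sigma/n,\dots,k_n-\Sigma/n),\qquad\beta=(q-\Phi\alpha)/\Sigma .
\]
The numerator of $\beta$ vanishes on $\Sigma=0$. Thus $\alpha$ and $\beta$ are even, $\tau$-regular and supported as stated. We take $\rho_n=-\alpha$ and $\gamma_n=\beta$.

It remains to check that the cubic correction does not alter $\Theta f_4$. That correction has an argument of modulus at most $2$. If $G_2$ is inserted in this argument, then by Lemma \ref{nf} both its inputs have modulus at most $K$. If $G_2$ is inserted elsewhere, this argument remains. So each quartic term produced has a modulus at most $K$, besides one that is $\gtrsim\lambda_j$. Since $|\Sigma|\lesssim1$, $\Theta$ vanishes on it.
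\end{proof}

We apply the lemma in two situations. In the first, fix $\sigma$ and $k_0\ge\lambda_j$, and let $Z$ be the part of $b_\sigma$ with $k>0$. For a real symmetric $\tau$-regular symbol $d(\kappa,\kappa')$ supported within $O(1)$ of $(k_0,k_0)$, put
\begin{equation}\label{rho2}
\rho_2=\iint d(\kappa,\kappa')\hat Z(\kappa)\overline{\hat Z(\kappa')}\,e^{i(\kappa-\kappa')y}d\kappa\,d\kappa',\qquad
V(\kappa,\kappa')=\frac{\Omega(\kappa)-\Omega(\kappa')}{\kappa-\kappa'} .
\end{equation}
Let $\gamma_2$ be the same expression with $dV$ in place of $d$. Then $f_2=0$, and the other hypotheses of Lemma \ref{corr} follow from Lemma \ref{nf}. We denote the corrected pair by $(\rho,\gamma)$.

\begin{lemma}\label{high}
Each term of $\rho$ and $\gamma$ has a frequency with sign $\sigma$ whose modulus is within $O(\tau)$ of the projection of the support of $d$. A cubic term has a second modulus equal to $k_0+O(1)$ and a third at most $2$. In a quartic term all moduli are at least $k_0/4$. With $w=\langle k_0\rangle^{m+1}$,
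\begin{equation}\label{hest}
w^2\|\rho\|_{L^\infty L^1}\la E_{j-1}^2,\qquad
w^2\|\rho-\rho_2\|_{L^\infty L^1}\la\ve E_{j-1}^2,\qquad
w^2\|f\|_{L^1}\la B_{j-1}^2+S_{j-1}^6+\nu .
\end{equation}
\end{lemma}
\begin{proof}
The statements on supports follow from Lemma \ref{corr} and its proof. In every term of $\rho$, $\gamma$ and $f$ the frequencies form two groups with sums $\pm k_0+O(1)$. This is true of $\rho_2$, and it is preserved by the corrections and by inserting $G_n$ in an argument. So \eqref{kernel} and \eqref{sum} apply. For the first two bounds we place two factors of modulus at least $k_0/4$ in $L^2$ and the others in $L^\infty$.

The terms of $f$ of degree greater than $4M$, and those containing $\mathcal R$, contribute $\la T\ve^{4M}\le\nu$ by \eqref{basic} and \eqref{start}. The other terms are covered by Lemma \ref{prod}, except for the quadruples excluded in (i). Such a quadruple meets the support of the corrected source only if one of its moduli exceeds $4\Lambda$. As $|\Sigma|\lesssim1$, all four boxes then have modulus at least $\Lambda$. By \eqref{H} their weighted product is $\lesssim T\ve^{4M}\le\nu$.
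\end{proof}

The second situation concerns all the low frequencies at once. From \eqref{lag} we have $pr_y=(\frac12r^2h)_y+\frac13h_{tt}h_y$, and hence the exact conservation law $\partial_t\mathfrak m+\partial_y\mathfrak s=0$, where
\[
\mathfrak m=ru-\tfrac13h_th_y-\tfrac16(ru_y)_y,\qquad
\mathfrak s=\tfrac12u^2+rp-\tfrac12r^2h+\tfrac16h_t^2+\tfrac16(ru_y)_t .
\]
Apart from the last terms, which cancel each other, this is the law associated with translations in $y$; cf. \cite{GKK}. Using $h_t=-h^2u_y$ and $(ru_y)_t=-u_y^2-rp_{yy}$, we expand $\mathfrak m$ and $\mathfrak s$ as power series in $b$. Their symbols are even and smooth, of polynomial growth. At first order $p_{yy}=3(p-r)$, so the quadratic part of $\mathfrak s$ is $\frac12(u^2+rp)$. In terms of $b$ this is
\begin{equation}\label{s2}
\mathfrak s_2(b)=\sum_\sigma\bigl(c(D)b_\sigma\bigr)^2+d_*[b],\qquad d_*=\tfrac14\bigl(c(k_1)-c(k_2)\bigr)^2 .
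\end{equation}

\begin{lemma}\label{low}
Let $1\le j\le J$ and $L=\varphi(D/4\lambda_j)$. There is a pair $(\rho,\gamma)$ with $1$-regular symbols, in which all moduli are $\lesssim\lambda_j$, whose quadratic parts are $\varphi(D)\mathfrak m_2(Lb)$ and $\varphi(D)\mathfrak s_2(Lb)$, and such that
\[
\|\rho\|_{L^\infty L^1}\la\ve^2,\qquad\|f\|_{L^1}\la B_{j-1}^2+S_{j-1}^6+\nu .
\]
\end{lemma}
\begin{proof}
Start from $\varphi(D)\mathfrak m(Lb)$ and $\varphi(D)\mathfrak s(Lb)$, truncated after degree $4M$. Every small smooth $b$ is an initial value of a solution, so the conservation law is an identity between power series in $b$. Apply it with $Lb$ in place of $b$. Up to degree $4M$ the source is then
\[
-i\varphi(D)\,\mathfrak m'(Lb)\Bigl[\sum_n\bigl(LG_n[b]-G_n[Lb]\bigr)\Bigr].
\]
It has no quadratic part, and its symbols vanish if all moduli are at most $\lambda_j/4M$. By Lemma \ref{nf} its cubic part has the support required in Lemma \ref{corr}. Apply that lemma with $\tau=1$. Both $f_3$ and $f_4$ have an argument in the support of $L$, and on the support of $\Theta f_4$ the moduli are comparable. Hence all moduli in the corrections are $\lesssim\lambda_j$. The estimates follow as in Lemma \ref{high}, using $\sum w_I^{-1}\la1$ in place of \eqref{sum}.
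\end{proof}

\subsection{Energy and bilinear estimates}
Given two pairs satisfying \eqref{df}, differentiate $\iint_{y>y'}\rho^0(y)\rho^1(y')\,dy\,dy'$ with respect to $t$. This gives the one-dimensional interaction Morawetz inequality
\begin{equation}\label{mor}
\Bigl|\int_0^T\!\!\int(\rho^0\gamma^1-\gamma^0\rho^1)\,dy\,dt\Bigr|
\le\|\rho^0\|_{L^\infty L^1}\bigl(2\|\rho^1\|_{L^\infty L^1}+\|f^1\|_{L^1}\bigr)+\|f^0\|_{L^1}\|\rho^1\|_{L^\infty L^1}.
\end{equation}
It remains valid if one of the pairs is translated in $y$.

\begin{proposition}\label{EB}
For $2\le j\le J$,
\begin{align}
E_j^2&\la\ve E_{j-1}^2+B_{j-1}^2+S_{j-1}^6+\nu,\label{E}\\
B_j^2&\la\ve X_{j-2}+\nu.\label{B}
\end{align}
\end{proposition}
\begin{proof}
We may assume that the centres of the boxes are nonnegative. For $k_I\ge\lambda_j$ let $(\rho_I,\gamma_I)$ be the pair of Lemma \ref{high} with $d=\chi_I(\kappa)\chi_I(\kappa')$ and $\tau=\delta$. The quadratic part of $\rho_I$ is $|b_I|^2$. Integrate \eqref{df} over $[0,t]\times\R$. By our choice of $s$ we have $w_I\|b_I(0)\|\lesssim\ve^{2M}$, so \eqref{hest} gives \eqref{E}.

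To prove \eqref{B}, let $I$ and $I'$ be $j$-transversal, with $k_I\ge\lambda_j$ and $k_{I'}\le k_I$. By \eqref{kernel}, the quadratic part of $\gamma_I$ is $\Omega'(k_I)|b_I|^2$ plus a form in $b_I,\bar b_I$ whose kernel has mass $O(\delta)$. We distinguish three cases.

\emph{Case 1: $k_{I'}\ge\Lambda$.} By \eqref{H}, $w_I^2w_{I'}^2\|b_I\tau_zb_{I'}\|_{L^2}^2\lesssim T\ve^{4M}\le\nu$.

\emph{Case 2: $\lambda_{j-1}\le k_{I'}<\Lambda$.} Let $W=\sup_z\|b_I\tau_zb_{I'}\|_{L^2}$, which is finite. Apply \eqref{mor} to $(\rho_I,\gamma_I)$ and $\tau_z(\rho_{I'},\gamma_{I'})$, the latter constructed at level $j-1$. By \eqref{hest} and \eqref{basic}, the right-hand side is $\la(w_Iw_{I'})^{-2}\ve^2(X_{j-2}+\nu)$. The quartic part of the integral is
\[
\bigl(\Omega'(k_{I'})-\Omega'(k_I)\bigr)\|b_I\tau_zb_{I'}\|_{L^2}^2+O(\delta)W^2 ,
\]
where each $\Omega'$ carries the sign of its box. By \eqref{omega} and transversality, the first factor has modulus $\gtrsim\Lambda\delta$.

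Consider a term of degree at least five. By Lemma \ref{high} it contains a factor within $O(\delta)$ of $I$ and a factor within $O(\delta)$ of $I'$, up to conjugation. These two factors are $(j-2)$-transversal. If the term involves a cubic correction, the other two factors of that correction form a second such pair. Otherwise it involves a quartic correction, whose other three factors can be placed in $L^6$. In both cases at least one factor is left, and we place it in $L^\infty$. Applying \eqref{sum} to each of the two pairs, we see that these terms are
\[
\la(w_Iw_{I'})^{-2}\,\ve B_{j-2}(B_{j-2}+S_{j-2}^3).
\]
Taking the supremum over $z$ and absorbing $O(\delta)W^2$ gives the required bound.

\emph{Case 3: $k_{I'}<\lambda_{j-1}$.} Take $L$ and $(\rho,\gamma)$ from Lemma \ref{low} at level $j-1$, and put
\[
W=\sup_{z,\sigma}\|b_I\,\tau_zc(D)Lb_\sigma\|_{L^2}.
\]
Since $L=1$ on the support of $\chi_{I'}$, we have $\|b_I\tau_zb_{I'}\|_{L^2}\la W$. Apply \eqref{mor} to $(\rho_I,\gamma_I)$ and $\tau_z(\rho,\gamma)$. The right-hand side is $\la w_I^{-2}\ve^2(X_{j-2}+\nu)$.

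The quadratic parts of $\rho_I$ and $\gamma_I$ have spectrum in $[-2\delta,2\delta]$. In the quartic part of the integral we may therefore drop $\varphi(D)$ and multiply the symbol $d_*$ in \eqref{s2} by $\varphi(\Sigma/4\delta)$. Since $c$ is even, $d_*$ contains the factor $\Sigma^2$. Hence $d_*\varphi(\Sigma/4\delta)$ defines a form in $c(D)Lb$ whose kernel has mass $O(\lambda_{j-1}^C\delta)$. Similarly $\mathfrak m_2(Lb)$ is a form in $c(D)Lb$ whose kernel has mass $O(\lambda_{j-1}^C)$, and $|\Omega'(k_I)|\lesssim\lambda_j^{-3}$. So the quartic part equals
\[
\sum_\sigma\|b_I\,\tau_zc(D)Lb_\sigma\|_{L^2}^2+O\bigl(\lambda_{j-1}^C(\delta+\lambda_j^{-3})\bigr)W^2 .
\]
By \eqref{ell} the coefficient of $W^2$ tends to zero with $\ve$.

Each term of higher degree has two factors of modulus at least $k_I/4$, two factors of modulus $\lesssim\lambda_{j-1}$, and at least one more factor. These terms are therefore $\la w_I^{-2}\ve B_{j-1}^2$. We take the supremum over $z$ and absorb as before. Since $w_{I'}\la1$, this proves \eqref{B}.
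\end{proof}

\subsection{The $L^6$ estimate}
\begin{proposition}\label{Sprop}
For $2\le j\le J$,
\begin{equation}\label{S}
S_j^6\lesssim\delta^{1/2}S_{j-1}^6+\delta^{-C}\bigl(B_{j-1}X_{j-1}^{1/2}+\ve X_{j-1}+\nu\bigr).
\end{equation}
\end{proposition}
\begin{proof}
If $k_0>\Lambda+1$, the expression in the definition of $S_j^6$ is $\la T\ve^{6M}\le\nu$ by \eqref{H}. So fix $\sigma$ and $\lambda_j\le k_0\le\Lambda+1$. The weight at $k_0$ is then $\lesssim\Lambda^C$. We call a quantity \emph{admissible} if it is $\la B_{j-1}X_{j-1}^{1/2}+\ve X_{j-1}+\nu$.

Let $\vartheta(k)=\varphi((k-k_0)/4)^3$. For $n=0,1$ let $(\rho^n,\gamma^n)$ be the pair of Lemma \ref{high} with $\tau=1$ and
\[
d^n(\kappa,\kappa')=\vartheta(\kappa)\vartheta(\kappa')\Bigl(\frac{\kappa+\kappa'}2-k_0\Bigr)^n .
\]
By \eqref{mor} and \eqref{hest}, the integral
\[
\mathcal I=-\sigma\int_0^T\!\!\int(\rho^0\gamma^1-\gamma^0\rho^1)\,dy\,dt
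\]
is admissible. We examine its terms according to their degree.

\emph{Quartic terms.} Let $\kappa_1,\kappa_2$ be the frequencies of $Z$ and $\kappa_3,\kappa_4$ those of $\bar Z$, so that $\kappa_1+\kappa_2=\kappa_3+\kappa_4$. Write $\Pi=\prod_i\vartheta(\kappa_i)$. The quartic part of $\int(\rho^0\gamma^1-\gamma^0\rho^1)dy$ has the symbol
\[
\Pi\Bigl(\frac{\kappa_2+\kappa_4}2-k_0\Bigr)\bigl(V(\kappa_2,\kappa_4)-V(\kappa_1,\kappa_3)\bigr).
\]
The last factor equals $(\kappa_4-\kappa_1)e$, with $e$ as in \eqref{phase}. Averaging with the symbol obtained by exchanging $(\kappa_1,\kappa_3)$ and $(\kappa_2,\kappa_4)$, we find that the quartic part of $\mathcal I$ has the symbol $\frac12\Pi(\kappa_1-\kappa_4)^2|e|$.

Put $A(\kappa,\kappa')=\int_0^1|\Omega''(\kappa+t(\kappa'-\kappa))|dt$. Let $Y$ be the form \eqref{rho2} with $d$ replaced by $\vartheta(\kappa)\vartheta(\kappa')(\kappa-\kappa')A(\kappa,\kappa')^{1/2}$. Then $\frac12\|Y\|^2$ has the symbol
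\[
\tfrac12\Pi(\kappa_1-\kappa_4)^2\bigl(A(\kappa_1,\kappa_4)A(\kappa_3,\kappa_2)\bigr)^{1/2}.
\]
At $\kappa_1=\kappa_3$ the square root equals $|e|$. By \eqref{phase}, the difference of the two symbols is therefore $\Phi\alpha$, where $\alpha$ is $1$-regular, is supported within $O(1)$ of $k_0$ in each variable, and contains the factor $\kappa_1-\kappa_4$.

By \eqref{beq}, the integrated form with symbol $\Phi\alpha$ is $i\frac d{dt}\int\alpha[Z,Z,\bar Z,\bar Z]dy$ plus forms of higher degree and terms containing $\mathcal R$. The boundary terms at $t=0,T$ are $\la\ve^2E_{j-1}^2$. Thus, up to admissible quantities, $\mathcal I$ is the sum of $\frac12\|Y\|_{L^2}^2$ and integrated forms of degree at least five. These forms have $1$-regular symbols, and each has a modulus $\gtrsim\lambda_j$. By Lemma \ref{prod}(ii) all their parts are admissible, except for the sextuples without a $(j-1)$-transversal pair.

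\emph{The sextic symbol on the diagonal.} In such a sextuple all six moduli are within $O(\Lambda^5\delta)$ of one another and within $O(1)$ of $k_0$. Three factors come from $Z$ and three from $\bar Z$. Cubic corrections do not contribute, since they have a modulus at most $2$. We compute the symbol when all six $\kappa_i$ equal some $k$. The sextic terms generated by $\alpha$ vanish there, because $\alpha$ vanishes on the diagonal.

Near the diagonal the cubic term in the equation for $Z$ has a real symbol $\mathcal G(\kappa_1,\kappa_2,\kappa_3)$, with $\mathcal G(k,k,k)=g(k)$. Before symmetrization, the quartic source of \eqref{rho2} has the symbol
\[
f_4=d(\kappa_1+\kappa_2-\kappa_3,\kappa_4)\,\mathcal G(\kappa_1,\kappa_2,\kappa_3)
-d(\kappa_1,\kappa_3+\kappa_4-\kappa_2)\,\mathcal G(\kappa_3,\kappa_4,\kappa_2).
\]
Here $\Theta=1$, so after symmetrization $f_4=-\Phi\rho_4+\Sigma\gamma_4$. Evaluate this at $\kappa_1=\kappa_2=k+t$, $\kappa_3=\kappa_4=k$, where symmetrization has no effect, and differentiate at $t=0$. Writing $d(k)=d(k,k)$, we obtain on the diagonal
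\[
2(\gamma_4-\Omega'\rho_4)=g\,d'+d\,(\partial_1+\partial_2-\partial_3)\mathcal G .
\]
On the diagonal $\gamma_2=\Omega'd$, $d^0=\vartheta^2$ and $d^1=(k-k_0)\vartheta^2$. The sextic symbol of $\rho^0\gamma^1-\gamma^0\rho^1$ there is therefore
\[
d^0(\gamma_4^1-\Omega'\rho_4^1)-d^1(\gamma_4^0-\Omega'\rho_4^0)
=\tfrac12g\bigl(d^0(d^1)'-d^1(d^0)'\bigr)=\tfrac12g\vartheta^4 .
\]
By Lemma \ref{defoc}, the corresponding value for $\mathcal I$ is $\frac12|g|\vartheta^4$.

\emph{Conclusion.} Let $\tilde Z$ be obtained from $Z$ by the smooth multiplier $(|g|/2)^{1/6}\vartheta^{2/3}$. The symbol of $\int|\tilde Z|^6dy$ has the same value $\frac12|g|\vartheta^4$ on the diagonal. Subtract this form from the sextic part. The difference is $1$-regular and vanishes on the diagonal. Its sextuples with a transversal pair are admissible. On each of the other sextuples its kernel has mass $\lesssim\Lambda^C\delta$ by \eqref{kernel}, and a given box occurs in $\lesssim\Lambda^{25}$ of them. By H\"older's inequality their total is $\lesssim\Lambda^C\delta S_{j-1}^6$. We have shown that
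\[
\tfrac12\|Y\|_{L^2}^2+\|\tilde Z\|_{L^6}^6\lesssim\Lambda^C\delta\,S_{j-1}^6+\text{admissible terms}.
\]
Finally, consider the map from $\tilde Z$ to the family of the $b_I$ with $\sigma_I=\sigma$ and $|k_I-k_0|\le1$. It is bounded from $L^2$ to $\ell^2L^2$ and from $L^\infty$ to $\ell^\infty L^\infty$, uniformly in $\delta$ and $k_0$. By interpolation, $\sum_I\|b_I\|_{L^6}^6\lesssim\|\tilde Z\|_{L^6}^6$. Multiplying by the weight and using \eqref{ell}, we obtain \eqref{S}.
\end{proof}

\section{Almost global existence}
\subsection{The main theorem}
\begin{theorem}\label{main}
Let $M\ge2$ and $m\ge1$ be integers, and let $0<\theta<\frac12$. There is an integer $s$ such that for every $R>0$ there is $\ve_0>0$ with the following property. If $0<\ve\le\ve_0$ and $(\eta_0,u_0)$ satisfies \eqref{data}, then the Cauchy problem for \eqref{serre} has a unique solution with
\[
(\eta-1,u)\in C\bigl([-\ve^{-M},\ve^{-M}];H^s\times H^{s+1}\bigr).
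\]
It satisfies $\frac12\le\eta\le2$ and
\[
\|\eta(t)-1\|_m+\|u(t)\|_{m+1}\le\ve^{1-\theta}\qquad\text{for }|t|\le\ve^{-M}.
\]
\end{theorem}
\begin{proof}
Uniqueness follows from \cite{Li}. By the symmetry $(t,u)\mapsto(-t,-u)$ it suffices to consider $t\ge0$. Take the parameters of section 3.1. Interpolation in \eqref{data} shows that $\eta_0$ is uniformly close to $1$ and that $\|a(0)\|_*\lesssim\ve^{3/4}$. Moreover $\|b(0)\|_s\lesssim1$, so that $w_I\|b_I(0)\|\lesssim\ve^{2M}$ for $|k_I|\ge\lambda_0$. Hence \eqref{H} holds for some $T>0$.

Let $T$ be any time for which \eqref{H} holds. Fix $0\le i\le J-\ell-3$ and put $U=X_i+\nu/\ve$. By \eqref{B},
\[
B_j^2\la\ve U\qquad\text{for }j\ge i+2 .
\]
Inserting this in \eqref{S} and using \eqref{ell}, we get
\[
S_j^6\lesssim\delta^{1/2}S_{j-1}^6+\ve^{2/5}U\qquad\text{for }j\ge i+3 .
\]
We apply this inequality $\ell$ times, starting from $S_{i+2}^6\le U$. Since $\delta^{\ell/2}=\ve^{1/2}$, it gives $S_{i+\ell+2}^6\lesssim\ve^{2/5}U$. Then \eqref{E} yields $E_{i+\ell+3}^2\la\ve^{2/5}U$. For small $\ve$ we conclude that
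\[
X_{i+\ell+3}\le\ve^{1/4}\bigl(X_i+\nu/\ve\bigr).
\]
Iterating $16M$ times and using \eqref{start}, we find
\[
X_J\le\ve^{4M}X_0+\nu/\ve\le2\ve^{3M-1}.
\]
In particular $E_J\le\frac12\ve^M$. By \eqref{basic} and \eqref{ell} we also have $\|a(t)\|_*\lesssim\ve^{1-\theta/2}$ on $[0,T]$.

The last two bounds in \eqref{H} thus hold with a strict improvement. The quantities involved are continuous in $T$, and the solution can be continued in $H^s$ while $\|a\|_*$ is small. Hence \eqref{H} holds with $T=\ve^{-M}$. Since $\|a\|_m\lesssim\|a\|_*$, returning to the variable $x$ completes the proof.
\end{proof}

\subsection{The scaled equations}
With an amplitude parameter $\ve$, a shallowness parameter $\mu$ (denoted $\sigma^2$ in \cite{ADM}) and $\eta=1+\ve\zeta$, the system reads
\begin{equation}\label{scaled}
\zeta_t+(\eta u)_x=0,\qquad
u_t+\zeta_x+\ve uu_x-\frac{\mu}{3\eta}\bigl[\eta^3(u_{xt}+\ve uu_{xx}-\ve u_x^2)\bigr]_x=0 .
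\end{equation}

\begin{corollary}
Let $\kappa>0$ and $M\ge2$. There is $s$ such that for every $R>0$ there is $\ve_0>0$ with the following property. If
\[
0<\mu\le1,\qquad0<\ve\le\min(\ve_0,\mu^{1/4+\kappa}),\qquad\|\zeta_0\|_s+\|u_0\|_{s+1}\le R,
\]
then the solution of \eqref{scaled} exists in $H^s\times H^{s+1}$, with $\eta\ge\frac12$, for $|t|\le\ve^{-M}$.
\end{corollary}
\begin{proof}
The functions $\eta(\sqrt\mu\,x,\sqrt\mu\,t)$ and $\ve u(\sqrt\mu\,x,\sqrt\mu\,t)$ solve \eqref{serre}. Their initial distance from $(1,0)$ in $H^s\times H^{s+1}$ is at most $R\ve\mu^{-1/4}\le R\ve^{2\kappa'}$, where $\kappa'=2\kappa/(1+4\kappa)$. Apply Theorem \ref{main} with $\ve^{\kappa'}$ in place of $\ve$ and with an integer $M'\ge(M+2)/\kappa'$ in place of $M$. The solution of \eqref{scaled} then exists for $|t|\le\sqrt\mu\,\ve^{-M-2}$, and $\sqrt\mu\ge\ve^2$.
\end{proof}

\subsection{Remarks}
(i) The corollary covers the Boussinesq regime $\ve=O(\mu)$ and the Camassa--Holm regime $\ve=O(\sqrt\mu)$. In these regimes solutions of the shallow water equations typically break at a time of order $1/\ve$. The solutions of \eqref{scaled} remain smooth far beyond that time.

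(ii) A solitary wave of small amplitude $A$ differs from the state of rest by $O(A^{3/4})$ in every Sobolev norm. Theorem \ref{main} therefore applies to a superposition of a fixed number of such waves, with arbitrary positions and directions, and to its small smooth perturbations. These solutions stay smooth for any power of $1/A$, whereas an overtaking collision takes a time of order $A^{-3/2}$.

(iii) The theorem is not global, and $s$ depends on $M$. The length of the time interval enters the proof only through the trivial bound for $X_0$ and through the terms bounded by $\nu$. For a solitary wave the quantities $B_j$ and $S_j$ do grow with $T$. A global result would thus require a space-time quantity that vanishes on solitary waves.

(iv) The inequality \eqref{mor} uses the whole line. The theorem supplies there, for small energy and long times, the regularity and positivity that \cite{ADM} assumes for the periodic problem. It does not treat a fixed period, nor does it bound the growth in time of the constants in the Galerkin error estimates.

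\end{document}
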